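# Exact overlaps and the Hausdorff dimension of self-affine functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the coordinate functions of linearly parametrized affine zipper curves in $\mathbb R^d$. We prove that the Hausdorff and box dimensions of the graph of such a function agree, and are given by the matrix pressure, unless there is an exact overlap. The matrices may be arbitrary invertible contractions, and no separation is assumed. The main step is an entropy formula for projections of self-affine measures onto lines, which allows reducible and non-commuting linear parts. We apply the result to compactly supported wavelets.

## 1. Introduction and Statements

We work with the curves studied by Bárány, Kiss and Kolossváry [BKK].

**Definition 1.1.** Let $f_i(x)=A_ix+t_i$, $0\le i<N$, be invertible affine maps of $\mathbb R^d$ which contract some norm. They form an *affine zipper* with vertices $z_0,\dots,z_N$ and signature $\varepsilon\in\{0,1\}^N$ if $f_i$ sends $(z_0,z_N)$ to $(z_{i+\varepsilon_i},z_{i+1-\varepsilon_i})$.

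Cut $[0,1]$ into $N\ge2$ consecutive intervals of positive lengths $\lambda_i$. Let $g_i$ map $[0,1]$ affinely onto the $i$th one, reversing orientation when $\varepsilon_i=1$. The *linear parametrization* is the continuous map $v$ with $v\circ g_i=f_i\circ v$. We may assume that the curve $\Gamma=v([0,1])$ lies in no hyperplane.

Let $V$ be spanned by the constants and the coordinates of $v$. We call its elements *self-affine functions*. For a word $w=i_1\dots i_n$ put $f_w=f_{i_1}\circ\dots\circ f_{i_n}$, define $A_w,g_w,\lambda_w$ likewise, and set $T_w\phi=\phi\circ g_w$. Every finite-dimensional space of continuous functions which contains the constants, and on which the $T_i$ act invertibly, arises in this way.

For non-constant $\phi\in V$ define
$$D(\phi)=\inf\Big\{t\ge1:\ \sum_w\operatorname{osc}(T_w\phi)\,\lambda_w^{t-1}<\infty\Big\},$$
where the sum runs over all finite words. Covering by squares gives $\overline{\dim}_B\operatorname{Graph}\phi\le D(\phi)$. If the $T_w\phi$ and the constants span $V$, the oscillation can be replaced by $\|A_w\|$. Then $D(\phi)=1-P(1)$, where $P$ is the pressure that governs the Hölder spectrum in [BKK].

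The Hausdorff dimension is harder, and [BKK] points out how little was known about it for self-affine curves. Ledrappier [Le] reduced the problem for certain graphs to the dimension of projected measures. Hochman's entropy method [Ho] led to the planar theorem of Bárány, Hochman and Rapaport [BHR], and to a formula for scalar interpolation functions [BRS]. Małysz [Mł] treated vector-valued interpolation functions with scalar vertical factors. Ren and Shen [RS] proved a dichotomy for Weierstrass-type functions.

In higher dimension, projections onto lines were studied under irreducibility and separation assumptions by Rapaport [Ra]; see also [BKäK]. Li, Pan and Zhang [LPZ] need no separation, but they assume simple Lyapunov spectrum and transversality, and their formula involves the Furstenberg entropy, which they do not compute. The exact overlaps conjecture on the line was recently proved by OpenAI [OA] and by Kittle and Kogler [KK]. That argument uses commutativity in an essential way.

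The dimension can drop. Take $f_0(y)=y/2$, $f_1=f_2=f_3=(y+1)/2$, $\lambda_i=1/4$ and $\varepsilon=(0,0,1,0)$. Then $D(v)=3/2$, while McMullen's argument [Mc] gives Hausdorff dimension $\log_2(1+\sqrt3)$. We show that a coincidence between maps is the only possible cause of such a drop.

**Definition 1.2.** A subspace $\mathbb R\subsetneq W\subseteq V$ is *periodic* if there are only finitely many subspaces $T_wW$. It has an *exact overlap* if $T_w=T_{w'}$ on $W$ for two distinct words of equal length. A *tangent* of $\phi$ is a limit of functions $aT_w\phi+c$ with $a,c\in\mathbb R$.

**Theorem 1.3.** *Let $\phi$ be a non-constant self-affine function. If no periodic subspace spanned by tangents of $\phi$ has an exact overlap, then*
$$\dim_H\operatorname{Graph}\phi=\dim_B\operatorname{Graph}\phi=D(\phi).$$

If the matrices are strongly irreducible, then $V$ is the only periodic subspace. This gives the following special case.

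**Corollary 1.4.** *Suppose that the $A_i$ are strongly irreducible and the $f_i$ generate a free semigroup, for instance because $v$ is injective. Then the graph of every non-constant $\phi\in V$ has Hausdorff dimension $1-P(1)$.*

Theorem 1.3 follows from a result on general self-affine measures. An *admissible system* is a finite family of invertible affine maps $f_b$, $b\in\mathcal B$, of $\mathbb R^d$, with positive probabilities $p_b$, such that:

- $\|A_b\|<1$ for every $b$;
- the attractor $\mathcal K$ lies in no hyperplane;
- the group generated by the $f_b$ has connected Zariski closure.

Let $b_1,b_2,\dots$ be independent with law $p$, let $w=b_1\dots b_n$, and let $\mu$ be the law of $x=\lim f_w(0)$. With $H$ for entropy and $I$ for mutual information, put
$$h=\lim\tfrac1nH(f_w),\qquad h_F=I(b_1;x),\qquad\chi=-\lim\tfrac1n\mathbb E\log\|A_w\|.$$

**Theorem 1.5.** *Consider an admissible system. Let $\nu$ be an ergodic stationary measure for the maps $\psi\mapsto\psi\circ A_b$ on the projective space of linear functionals, giving measure zero to every proper subspace. Then $\psi_*\mu$ has entropy dimension $\min\{1,h/\chi\}$ for $\nu$-a.e. $\psi$.*

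Every ergodic stationary measure has the required property on a quotient system; see Section 5. Our replacement for exponential separation is the next theorem. Here $\mathcal D_s$ denotes the dyadic partition of a finite-dimensional space into cubes of side comparable to $e^{-s}$.

**Theorem 1.6.** *If an admissible system satisfies $h_F<\chi$, then $H(f_w\mid\mathcal D_{Cn}(f_w))=o(n)$ for some constant $C$.*

The entropy growth argument goes back to [Ho], and the use of $I(b_1;x)$ to Feng and Hu [FH]. In the commutative step we use the idea of [OA, KK] of adding independent copies. The main new steps are an induction along invariant subspaces and a linear lower bound on information for non-commuting matrices.

Section 2 collects estimates on information at small scales. Sections 3, 4 and 5 prove Theorems 1.6, 1.5 and 1.3, in this order. Section 6 applies Theorem 1.3 to wavelets.

## 2. Information at small scales

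Fix an admissible system and a point $x_0\in\mathcal K$. The norm of an affine map $\Theta$ is $\sup_{\mathcal K}|\Theta|$. Thus $e^{-Cn}\|\Theta\|\le\|\Theta\circ f_w\|\le\|\Theta\|$. The constants $c,C>0$ may change from line to line.

For a bounded random vector $X\in\mathbb R^k$ put $Y_s=X+B(e^{-2s})$, where $B$ is an independent Brownian motion, and let $\mathsf H(X,s)=I(X;Y_s)$. This function is increasing and $k$-Lipschitz in $s$. It differs from $H(\mathcal D_s(X))$ by $O(1)$, and $\mathsf H(AX+t,s)\le\mathsf H(X,s+\log\|A\|)$. We use four standard facts, in which $\Theta$ takes finitely many values.

**(F1)** As $s\to\infty$, $I(\Theta;Y_s)$ increases to $I(\Theta;X)$. If $s'<s$ and $\mathcal A$ is a randomised function of $\Theta$, the chain rule gives
$$I(\Theta;Y_s)-I(\Theta;Y_{s'})=I(\Theta;Y_s\mid Y_{s'})\ge I(\Theta;Y_s\mid Y_{s'},\mathcal A).$$
The same inequality holds with $X$ in place of $\Theta$.

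**(F2)** If $X=\Theta(x)$, where $\Theta$ is independent of $x$ and its values have diameter at most $r$, then $I(\Theta;Y_s)\le Cr^2e^{2s}$.

**(F3)** Suppose that $\Theta$ has $M$ values, and $(\Theta,Y)$ and $(\Theta,Y')$ are within $\eta\le1/2$ in total variation. Then $|I(\Theta;Y)-I(\Theta;Y')|\le\eta\log(eM/\eta)$. Moving $X$ by at most $\eta e^{-s}$ changes the law of $(\Theta,Y_s)$ by at most $\eta$.

**(F4)** For independent $R,R_1,R_2$, differential entropy satisfies $\mathrm h(R+R_1+R_2)+\mathrm h(R)\le\mathrm h(R+R_1)+\mathrm h(R+R_2)$; see [Md]. Hence the entropy gained by adding independent summands to $R$ is subadditive.

**Lemma 2.1.** *There is $\alpha>0$ such that $\mu\{|\Theta|\le\epsilon\|\Theta\|\}\le C\epsilon^\alpha$ for every affine $\Theta\ne0$.*

*Proof.* For some fixed $j$, every $\Theta$ satisfies $|\Theta|\ge\|\Theta\|/2$ on some cylinder of level $j$. Apply this successively to the maps $\Theta\circ f_w$, with $|w|=0,j,2j,\dots$. After $i$ steps we have $|\Theta(x)|\ge e^{-Ci}\|\Theta\|$ outside an event of probability $(1-c)^i$. ∎

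For a finitely valued random vector $\Theta$, define its *pair mass*
$$\mathsf Q_\Theta(s)=\max\mathbb P\big(e^{-s-1}<\|\Theta-\Theta'\|\le e^{-s}\big),$$
where the maximum is over exchangeable pairs $(\Theta,\Theta')$ with the given marginal.

**Lemma 2.2.** *For every $\epsilon>0$ there is $C_\epsilon$ such that, for $s<s'$,*
$$H(\mathcal D_{s'}(\Theta)\mid\mathcal D_s(\Theta))\le\epsilon(s'-s)+C_\epsilon+C_\epsilon\int_s^{s'}\mathsf Q_\Theta.$$

*Proof.* Let $q\ge1$, and let $\Theta'$ be a conditionally independent copy of $\Theta$ given $\mathcal D_s(\Theta)$. Conditioning on $\Theta'$ gives
$$H(\mathcal D_{s+q}(\Theta)\mid\mathcal D_s(\Theta))\le C+Cq\,\mathbb P(\|\Theta-\Theta'\|>e^{-s-q})\le C+Cq\int_{s-C}^{s+q}\mathsf Q_\Theta.$$
Take $q$ large and sum over consecutive intervals of length $q$. ∎

The next lemma is a vector version of [KK, Theorem 1.3], and we follow the proof given there.

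**Lemma 2.3.** *For independent finitely valued $X_1,\dots,X_M\in\mathbb R^k$,*
$$\sum_iH(X_i)-H\Big(\sum_iX_i\Big)\le C_kM\sum_i\int\mathsf Q_{X_i}.$$

*Proof.* For independent finitely valued real $X,Y$ with independent copies $X',Y'$, [KK, Lemma 2.2] states that
$$\int H(\mathbf 1_{X\le a}\mid X+Y)\,da\le9\big(\mathbb E|X-X'|+\mathbb E|Y-Y'|\big).\tag{2.1}$$
Cut each coordinate axis of each $X_i$ by an independent Poisson process of intensity $t$. Let $J(t)$ be the expected entropy of the resulting cells of $X_1,\dots,X_M$, given $\sum X_i$. It increases from $0$ to the left side of the lemma.

By the Margulis–Russo formula, $J'(t)$ is the expected entropy added by one more cut, integrated over its position. Apply (2.1) to each coordinate, conditionally on the cells. We get $J'(t)\le C_kM\sum_i\mathbb E\|X_i-X_{i,t}'\|$, where $X'_{i,t}$ is a conditionally independent copy of $X_i$ given its cell.

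Let $\Delta$ be the sum of the side lengths of this cell. Then $t\Delta$ is a sum of $2k$ independent standard exponentials, independent of $X_i$. Reweighting by $4^{-k}e^{t\Delta/2}$ therefore gives another exchangeable pair with the same marginal. So
$$\mathbb P\big(e^{-s-1}<\|X_i-X'_{i,t}\|\le e^{-s}\big)\le4^k\exp(-cte^{-s})\,\mathsf Q_{X_i}(s).$$
Multiply by $e^{-s}$ and integrate in $s$ and $t$. ∎

We say that $X$ is *$(\delta,m)$-porous at $s$* if $\mathsf H(X,s)-\mathsf H(X,s-m)\le(1-\delta)m$.

**Proposition 2.4.** *Let $\delta,\epsilon>0$. For every sufficiently large $m$ there are $\ell,a,c>0$ with the following property.*

*Let $\Theta:\mathbb R^d\to\mathbb R^k$, $k\le d$, be a finitely valued random affine map independent of $x$. Put $X=\Theta(x)$ and $u=b_1\dots b_\ell$. Take a pair realising $\mathsf Q_\Theta(s)$, and let $\mathcal P$ be the event in its definition. Let $\mathcal R$ be the event that $(\Theta f_u)_*\mu$ is $(\delta,m)$-porous at $s$. Then*
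$$I(\Theta;Y_s\mid Y_{s-a},u)\ge c\big(\mathbb P(\mathcal P\cap\mathcal R)-\epsilon\,\mathsf Q_\Theta(s)\big).$$

*Proof.* Rescale so that $s=0$, and write $Z,Z'$ for independent standard Gaussians. First let $X_0$ be porous at $0$, and let $e^{-q}\le|t|\le1$. Take $M=\lceil e^{2m}\rceil$ independent fair bits $\beta_i$ and put $R=Z+t\sum\beta_i$.

The density of $R$ is at most $C_qe^{-m}$, so $\mathrm h(R)\ge m-C_q$. Also $\mathrm h(R+e^mZ')\le km+C$. By (F4),
$$\mathrm h(X_0+R)\ge\mathrm h(X_0+e^mZ')-(k-1)m-C_q\ge\mathrm h(X_0+Z)+\delta m-C_q.$$
For large $m$, subadditivity now gives
$$I(\beta_1;X_0+\beta_1t+Z)\ge1/M.\tag{2.2}$$

By (F1) we may condition on $u$ and on the unordered pair $\{\Theta,\Theta'\}$, which leaves a fair choice between two maps. On $\mathcal P$, the map $(\Theta'-\Theta)f_u$ is within $Ce^{-c\ell}$ of the constant $t=(\Theta'-\Theta)(f_ux_0)$. By Lemma 2.1 we can fix $q$ so that $|t|\ge e^{-q}$ with conditional probability at least $1-\epsilon$, for all large $\ell$.

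If $\mathcal R$ also holds, then (2.2) and (F3) show that $Y_0$ carries information at least $1/(2M)$ about the choice, once $\ell$ is large. By (F2), $Y_{-a}$ carries at most $1/(4M)$, once $a$ is large. ∎

## 3. Systems with small Furstenberg entropy

Put $C_0=1+\max_b\log\|A_b^{-1}\|$. Since the maps are invertible, the chain rule gives $I(w;x)=nh_F$.

**Lemma 3.1.** *Let $\mathcal A$ be a randomised function of $w$ which confines $f_w$ to a set of diameter $O(e^{-C_0n})$. Then, uniformly in $\mathcal A$, we have $I(w;x\mid\mathcal A)=o(n)$ and $H(\mathcal A)\ge nh_F-o(n)$.*

*Proof.* Take $X=x$ and $s=C_0n$. In the chain rule for $I(w;Y_s)$, undoing the earlier maps leaves noise of size at most $e^{-n}$. So $I(w;Y_s)\ge nI(b_1;Y_n)=nh_F-o(n)$. By (F2), $I(w;Y_s\mid\mathcal A)=O(1)$. Hence $I(\mathcal A;x)\ge nh_F-o(n)$, which gives both claims. ∎

In the rest of this section we assume $h_F<\chi$. For a finitely valued random affine map $\Xi$ independent of $x$, take $X=x+\Xi(x)$ and define
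$$\mathcal I_k(\Xi,s)=I(\Xi;Y_s\mid b_1\dots b_k).$$
This quantity increases with $k$ and with $s$.

**Lemma 3.2.** *There are $\ell,c,\epsilon_0>0$ such that $\mathcal I_k(\Xi,s)\ge c\int_{-\infty}^s\mathsf Q_\Xi$ whenever $k\ge\ell$ and $\|\Xi\|\le\epsilon_0$.*

*Proof.* For every $s$,
$$\mathsf H(x,s)\le nh_F+\mathbb E\,\mathsf H(x,s+\log\|A_w\|)\le nh_F+\mathsf H(x,s-\chi n)+o(n),$$
and the error is uniform in $s$. Hence there is $\delta>0$ such that $\mu$ is $(3\delta,m)$-porous at every $s$, for all large $m$.

By (F1) and Markov's inequality, $(f_u)_*\mu$ is $(2\delta,m)$-porous at $s$ with probability at least $\delta$. Composing with $\mathrm{id}+\Xi$ changes $\mathsf H$ by $O(1)$. Since $u$ is independent of the pair, Proposition 2.4 with $\epsilon=\delta/2$ gives
$$\mathcal I_\ell(\Xi,t)-\mathcal I_\ell(\Xi,t-a)\ge c\,\mathsf Q_\Xi(t).$$
Integrate over $t\le s$. ∎

Pair mass can be far smaller than entropy, when the entropy comes from rare events at many different scales. For non-commuting matrices we overcome this by random conjugation.

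Let $E\neq0$ be a minimal invariant subspace of the $A_b$, and let $\mathfrak n$ be the space of affine maps $\mathbb R^d\to E$. For $\Xi\in\mathfrak n$ put $\mathrm{Ad}_u\Xi=A_u^{-1}\Xi\circ f_u$, so that
$$f_u^{-1}(\mathrm{id}+\Xi)f_u=\mathrm{id}+\mathrm{Ad}_u\Xi.$$

**Lemma 3.3.** *Suppose that the $A_b|_E$ do not commute. Fix $K,C_1\ge1$ and put $L=K\log n$. There is $C_2$ such that the following holds for large $n$.*

*For some $m\le2n$ there are disjoint sets $\Omega\subseteq\mathcal B^m$ of total probability at least $1/2$, each with a number $\Lambda\le Ce^{2C_0n}$, such that $\|\mathrm{Ad}_u\|\le\Lambda$ on $\Omega$ and*
$$\mathbb P\big(\|\mathrm{Ad}_u\Delta-\Delta'\|\le e^{-C_2L}\Lambda\|\Delta\|\ \big|\ u\in\Omega\big)\le e^{-C_1L}\tag{3.1}$$
*for all $\Delta,\Delta'\in\mathfrak n$ with $\Delta\ne0$.*

*Proof.* **Case 1: the image of the group in $\mathrm{PGL}(E)$ is unbounded.** We claim that the $\mathrm{Ad}_b$ preserve no common probability measure on $\mathbb P(\mathfrak n)$.

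Suppose they do. Among the subspaces of least dimension with positive measure, take one of largest measure, $\mathfrak n_0$. Its orbit is finite, so it is invariant by connectedness. By Furstenberg's lemma [Z, §3.2] the action on $\mathfrak n_0$ is conformal, hence semisimple.

The evaluation maps $e_y\in\operatorname{Hom}(\mathfrak n_0,E)$ satisfy $e_{f_by}=B_be_y$, where $B_be=A_b\circ e\circ\mathrm{Ad}_b$. As a tensor product of semisimple representations, this action is semisimple. The span of the differences $e_y-e_{y'}$ is invariant, and $B_w\to0$ on it. Project $e_y$ to this span along an invariant complement. The projection is equivariant, so it vanishes for $y\in\mathcal K$, and therefore for all $y$. Thus $e_y$ is independent of $y$, and $\mathfrak n_0$ consists of constant maps. Then $\mathfrak n_0=E$, which contradicts unboundedness.

We now use a theorem of Gorodetski, Kleptsyn and Monakov [GKM, §2]. If finitely many diffeomorphisms of a closed manifold preserve no common probability measure, there are $\alpha'>0$ and $\theta<1$ with this property: a random composition of length $m$ sends any given point into any given ball of radius $r>\theta^m$ with probability at most $Cr^{\alpha'}$.

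Take $\Omega=\mathcal B^m$, with $m$ a large constant multiple of $L$, and $\Lambda=e^{C_0m}$. Since $\|\mathrm{Ad}_u\Delta\|\ge e^{-Cm}\|\Delta\|$, (3.1) follows.

**Case 2: the image is bounded.** Then the $A_b|_E$ are similarities for some inner product. By connectedness we can write $A_b|_E=z_bk_b$. Here the $z_b$ are similarities commuting with all these factors, and the $k_b$ generate a dense subgroup of a compact connected semisimple group. This group is non-trivial, so by irreducibility it fixes no non-zero vector. Hence the Haar measure of $\{k:|ky-y'|\le\epsilon|y|\}$ is $O(\epsilon)$, uniformly in $y\neq0$ and $y'$.

By Varjú's theorem [V], in the form given in [Bo], the law of $k_w$ for $|w|=n$ is within $Ce^{-cn^{1/3}}$ of Haar measure in the Wasserstein metric. So the bound $O(\epsilon)$ also holds for $k_w^{-1}$, when $\epsilon$ is any fixed negative power of $n$.

Take $u=u_1u_2$ with $|u_1|=|u_2|=n$. Group the words by the number of occurrences of each letter, and let $\Omega$ range over the classes of probability at least $n^{-|\mathcal B|-1}$. On $\Omega$ the factor $z_u=z$ is constant. Put $\Lambda=C\|z^{-1}\|$. Then
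$$(\mathrm{Ad}_u\Delta)(x_0)=z^{-1}k_{u_2}^{-1}k_{u_1}^{-1}y+O(e^{-cn}\Lambda\|\Delta\|),\qquad y=\Delta(f_{u_1}x_0).$$
By Lemma 2.1, $|y|\ge\epsilon\|\Delta\|$ outside an event of probability $O(\epsilon^\alpha)$. Using the randomness of $u_2$, the first term lies in a given ball of radius $2\epsilon^2\Lambda\|\Delta\|$ with probability $O(\epsilon^\alpha+\epsilon)$. Conditioning on $\Omega$ costs a fixed power of $n$, so a sufficiently negative power $\epsilon$ gives (3.1). ∎

**Proposition 3.4.** *Suppose that the $A_b|_E$ do not commute, and fix $K\ge1$. For large $n$ there is $m\le2n$ with the following property.*

*Let $\Xi\in\mathfrak n$ take at most $|\mathcal B|^n$ values, with $\|\Xi\|\le e^{-4C_0n}$. Suppose that $\lfloor\log r\rfloor$ takes at most $n^{K-1}$ values as $r$ runs over the non-zero distances between them. Then, for a random word $u$ of length $m$,*
$$\mathbb E_u\,\mathcal I_n(\mathrm{Ad}_u\Xi,\infty)\ge cH(\Xi)-O(1).$$

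*Proof.* **Step 1: a separated tree.** Put $L=K\log n$ and $r_j=e^{-(j-1)L}$. Let $J$ be the set of $j$ for which some distance lies in $(r_{j+1},r_j]$. Then $|J|\le2n^{K-1}$.

For each $j\in J$ choose a grid with cells of diameter $r_{j+1}$, and discard the values within $r_{j+2}$ of a cell boundary. For suitable translates of the grids the discarded mass is $O(|J|e^{-L})=O(1/n)$. This changes $H(\Xi)$ by $O(1)$. By (F1) we may assume that nothing was discarded.

Taken in order, the grids organise the values into a tree. A vertex about to be split by grid $j$ has diameter at most $r_j$, by the definition of $J$. Its children are at least $r_{j+2}$ apart. Moreover, $H(\Xi)$ is the sum over $j$ of the expected entropies of these splittings.

Reveal the vertex, together with an independently sampled representative of each child. We may then write $\Xi=\Xi_0+\Delta$, where $\Xi_0$ is fixed and $H(\Delta)$ is the entropy of the splitting. Also $\|\Delta\|\le r_j$, and the values of $\Delta$ are $e^{-2L}r_j$-separated. In particular, there are at most $e^{CL}$ of them.

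**Step 2: one splitting.** Fix $\Omega$ and $\Lambda$ from Lemma 3.3, with $C_1$ chosen below. From now on $u$ is conditioned on $\Omega$. Define $s_j$ by $e^{-s_j}=e^{-(C_2+2)L}\Lambda r_j$. We claim that
$$\mathbb E_u\,\mathcal I_n(\mathrm{Ad}_u\Delta,s_j)\ge cH(\Delta)-e^{-2L}.\tag{3.2}$$

We may assume $H(\Delta)\ge e^{-2L}$. Take $M=\lceil L/H(\Delta)\rceil\le e^{3L}$ independent copies $(u_i,\Delta_i)$, and put
$$\Psi=\sum_i\mathrm{Ad}_{u_i}\Delta_i.$$
Let $\mathsf i$ be minus the logarithm of the probability of the sequence $(\Delta_1,\dots,\Delta_M)$. Then $L\le\mathbb E\mathsf i\le CL$.

For one copy, separate the values of probability below $e^{-C'L}$, with $C'$ large. This bounds its second moment by $C'LH(\Delta)+e^{-3L}$. Hence $\mathbb E\mathsf i^2\le CL^2$. So we can fix $C_3$, depending only on $d$, with $\mathbb E[\mathsf i;\,\mathsf i>C_3L]\le L/2$. Put $C_1=2C_3+1$.

At most $e^{C_3L}$ sequences have $\mathsf i\le C_3L$. For two of them, apply (3.1) at an index where they differ. The corresponding values of $\Psi$ are within $e^{-s_j}$ with probability at most $e^{-C_1L}$. So, with probability at least $1-e^{-L}$ over the $u_i$, all these values are $e^{-s_j}$-separated. In that case
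$$H(\mathcal D_{s_j}(\Psi))\ge L/2-O(1).$$
Since $\|\Psi\|\le e^{3L}\Lambda r_j\le e^{-s_j+CL}$, Lemmas 2.2 and 3.2 give $\mathbb E\,\mathcal I_n(\Psi,s_j)\ge cL$.

Given the first $n$ letters of $x$, each summand of $\Psi(x)$ is constant up to $e^{-cn}\Lambda r_j$. For constant summands, (F4) says that the information is subadditive. By (F3), the total cost of replacing them by constants is at most $e^{-cn+CL}$. Therefore
$$M\,\mathbb E_u\,\mathcal I_n(\mathrm{Ad}_u\Delta,s_j)\ge cL-o(1),$$
which proves (3.2).

**Step 3: summation.** We have $\|\mathrm{Ad}_u\Xi_0\|\le e^{-n}$. Apply the inverse of $\mathrm{id}+\mathrm{Ad}_u\Xi_0$ to the observation. This distorts the perturbation and the noise by a factor $1+O(e^{-n})$. By (F3), adding the fixed term $\Xi_0$ therefore changes the left side of (3.2) by at most $e^{-cn}$.

Define $s_j'$ by $e^{-s_j'}=e^L\Lambda r_j$. By (F2), the information at $s'_j$ is $O(e^{-2L})$. So (F1) gives
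$$\mathbb E_u\big[\mathcal I_n(\mathrm{Ad}_u\Xi,s_j)-\mathcal I_n(\mathrm{Ad}_u\Xi,s_j')\big]\ge c\,\mathbb EH(\Delta)-Ce^{-2L}.$$
The intervals $[s_j',s_j]$ have bounded overlap. Sum over $j\in J$ and average over $\Omega$. ∎

*Proof of Theorem 1.6.* We use induction on $d$, the case $d=0$ being trivial. The maps $\bar f_b$ induced on $\mathbb R^d/E$ form an admissible system. Passing to it does not increase $h_F$ and does not decrease $\chi$, so the theorem holds for it.

Choose $C\ge6C_0$ at least as large as its constant, and put $\mathcal C=\mathcal D_{Cn}(f_w)$. Then $H(\bar f_w\mid\mathcal C)=o(n)$. If the theorem fails, there are $\beta>0$ and infinitely many $n$ with
$$H(f_w\mid\mathcal C,\bar f_w)\ge3\beta n.\tag{3.3}$$
Given $\mathcal C$ and $\bar f_w$, choose one possible value $f_*$ and write $f_w=f_*\circ(\mathrm{id}+\Xi)$. Then $\Xi\in\mathfrak n$ and $\|\Xi\|\le e^{-4C_0n}$.

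**The $A_b|_E$ do not commute.** The entries of $f_w$ are integer polynomials in the entries of the generators. Their degrees are at most $n$ and their coefficients at most $e^{O(n)}$. So the differences between values of $\Xi$ are integer combinations of $R=n^{O(1)}$ fixed vectors, with coefficients at most $e^{O(n)}$.

Suppose that $M$ such differences have norms with successive ratios greater than $e$. Their subset sums are distinct, so $2^M\le(Me^{O(n)})^R$. Hence $M=n^{O(1)}$, and Proposition 3.4 applies for some fixed $K$.

Let $u$ be the $m$ letters after $w$, and let $u'$ be the next $n$ letters. We have
$$f_u^{-1}f_*^{-1}x=\tilde x+(\mathrm{Ad}_u\Xi)(\tilde x),$$
where $\tilde x$ has law $\mu$ and its coding begins with $u'$. Proposition 3.4 and (3.3) give
$$I(w;x\mid\mathcal C,\bar f_w,u,u')\ge cn.$$
This contradicts Lemma 3.1 for the word $wuu'$, which has length at most $4n$.

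**The $A_b|_E$ commute.** Split $w$ into blocks $w_j$ of a fixed length $k$, the last one possibly shorter. Let $\mathcal E$ record all the $\bar f_{w_j}$ and $A_{w_j}|_E$.

Each $A_{w_j}|_E$ has entropy $O(\log k)$. Also, $H(\bar f_{w_1})/k$ converges to $\inf_nH(\bar f_w)/n$. So $H(\mathcal E\mid\bar f_w)\le\beta n$ if $k$ is large. By (3.3), $H(f_w\mid\mathcal C,\mathcal E)\ge2\beta n$.

Given $\mathcal E$, the blocks are independent and $f_{w_j}=f_j^0+\Delta_j$. Here $f_j^0$ is fixed, and $\Delta_j\in\mathfrak n$ has linear part vanishing on $E$. Thus no cross terms appear in the composition, and
$$F=(A_w|_E)^{-1}(f_w-f_1^0f_2^0\cdots)$$
is a sum of $\lceil n/k\rceil$ independent terms, each with at most $|\mathcal B|^k$ values.

A sum of $M$ conditionally independent copies of $F$ depends only on how often each value occurs in each block. Its entropy is therefore at most $\lceil n/k\rceil|\mathcal B|^k\log(M+1)$. Fix $M$ so that this is at most $M\beta n$.

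Apply Lemma 2.3 after conditioning each copy on its own cell $\mathcal C$. Given $\mathcal C$ and $\mathcal E$, the variable $\Xi$ is a translate of $F$. We obtain $\mathbb E\int\mathsf Q_\Xi\ge cn$ for these conditional laws. By Lemma 3.2, $I(w;x\mid\mathcal C,\mathcal E,u')\ge cn$, where $u'$ consists of the $\ell$ letters after $w$. This again contradicts Lemma 3.1. ∎

## 4. Projections onto lines

Let $\nu$ be as in Theorem 1.5. We represent projective points by unit functionals. First we show that a typical functional does not nearly annihilate any of exponentially many given vectors.

**Lemma 4.1.** *For every $C_1$ there is $C_2$ such that, for any sets $\mathcal Y_n$ of at most $e^{C_1n}$ unit vectors,*
$$\nu\Big\{\psi:\min_{y\in\mathcal Y_n}|\psi(y)|\le e^{-C_2n}\Big\}\to0.$$

*Proof.* Let $\omega=(b_i)_{i\in\mathbb Z}$, with shift $\sigma$. Furstenberg's limit measures $\nu_\omega$ depend only on $(b_i)_{i\le0}$, are equivariant, and average to $\nu$. They disintegrate an ergodic measure for the skew product.

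The orbits of $\mathrm{PGL}_d(\mathbb R)$ on measures on projective space are locally closed [Z, Theorem 3.2.6]. Hence $\nu_\omega=g_\omega\nu_*$ almost surely, for a fixed $\nu_*$ whose stabiliser acts ergodically on it.

It follows that $\nu_*$ is carried by finitely many subspaces of the least dimension having positive measure. By Furstenberg's lemma, the stabiliser of each acts on it through a compact group. So the restriction of $\nu_*$ to each of them is the invariant measure on a compact orbit.

Let $\mathcal F(\omega)$ be the corresponding family of subspaces for $\nu_\omega$, and put
$$\rho(\omega,y)=\min_{F\in\mathcal F(\omega)}\ \max_{\psi\in F,\,|\psi|=1}|\psi(y)|.$$
Matrix coefficients of a compact Lie group are analytic. The sublevel estimate for finite-dimensional spaces of analytic functions [KM, §3] gives $\alpha'>0$ such that, whenever $\rho(\omega,y)>0$,
$$\nu_\omega\{\psi:|\psi(y)|\le\epsilon\rho(\omega,y)\}\le C(\omega)\epsilon^{\alpha'}.\tag{4.1}$$
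It therefore suffices to show that $\rho(\omega,y)\ge e^{-Cn}$ for all $y\in\mathcal Y_n$, with probability tending to one.

For each unit $y$ we have $\rho(\omega,y)>0$ almost surely, since $\nu$ charges no hyperplane. Also $\rho$ is $1$-Lipschitz in $y$. By compactness there is $\eta>0$ with $\mathbb P(\rho(\omega,y)>3\eta)\ge1/2$ for all unit $y$.

Choose $m$ and a function $\rho'$ of $b_{-m+1},\dots,b_0$ and $y$, such that $\sup_y|\rho-\rho'|\le\eta$ outside an exceptional set of probability at most $1/20$.

Let $y_i$ be the normalisation of $A_{b_{-im+1}}\cdots A_{b_0}y$. Given the letters defining $y_i$, the event $\rho'(\sigma^{-im}\omega,y_i)>2\eta$ has probability at least $2/5$. It depends only on $m$ further letters. By Azuma's inequality, it occurs for at least $M/5$ indices $i<M$, outside an event of probability $e^{-cM}$.

Take $M$ to be a large multiple of $n$, so that this holds for all $y\in\mathcal Y_n$ with probability tending to one. By the ergodic theorem, with probability tending to one, fewer than $M/10$ of the points $\sigma^{-im}\omega$ are exceptional. Then each $y$ has some $i<M$ with $\rho(\sigma^{-im}\omega,y_i)>\eta$. Equivariance gives $\rho(\omega,y)\ge\eta e^{-CmM}$. ∎

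Let $\psi_0$ have law $\nu$, independently of the letters. Put $\Theta_n=\psi_0\circ f_{b_1\dots b_n}$ and write its linear part as $e^{-S_n}\psi_n$. The process $(\psi_n,b_{n+1})$ is stationary and ergodic, and $c\le S_{n+1}-S_n\le C$. Since a set of full $\nu$-measure contains a basis, $S_n/n\to\chi$.

Write $\mathsf H(\psi,s)$ for $\mathsf H(\psi(x),s)$. With $X=\psi(x)$, define $\iota(\psi,s)=I(b_1;Y_s)$, and put
$$\kappa=\int\iota(\psi,\infty)\,d\nu,\qquad\gamma=\kappa/\chi.$$
For every bounded stopping time $\tau$, the chain rule gives
$$\mathsf H(\psi_0,s)=\mathbb E\Big[\sum_{j<\tau}\iota(\psi_j,s-S_j)+\mathsf H(\psi_\tau,s-S_\tau)\ \Big|\ \psi_0\Big].\tag{4.2}$$
Use $\tau(s)=\min\{j:S_j\ge s\}$. By the ergodic theorem and bounded convergence,
$$\mathsf H(\psi,s)/s\to\gamma\quad\text{for $\nu$-a.e. }\psi,\text{ and in }L^1(\nu).\tag{4.3}$$
In particular $\gamma\le1$. Also $n\kappa=I(w;\psi_0(x)\mid\psi_0)\le H(f_w)$, so $\kappa\le h$.

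**Lemma 4.2.** *If $\gamma<1$, then $H(\mathcal D_{C_1n}(\Theta_n)\mid\psi_0)\le\kappa n+o(n)$ for every $C_1>\chi$.*

*Proof.* Put $d(\psi,s)=\mathsf H(\psi,s+m)-\mathsf H(\psi,s)$. Applying (4.2) at $s$ and at $s+m$, with the same $\tau=\tau(s)$, gives
$$d(\psi_0,s)\ge\mathbb E[\mathsf H(\psi_\tau,m)\mid\psi_0]-C.$$
Each integer equals $\tau(s)$ on a set of $s$ of bounded length. So (4.3) yields
$$\int_0^T\mathbb E(\gamma m-d(\psi_0,s))_+\,ds\le\epsilon_mmT\qquad(T\ge1),$$
where $\epsilon_m\to0$. On the other hand, $\int_0^T\mathbb E\,d(\psi_0,s)\,ds=\gamma mT+o(T)$. Put $\delta=(1-\gamma)/2$. It follows that the expected length of the set of $s\le T$ at which $\psi_{0*}\mu$ is not $(\delta,m)$-porous is at most $C\epsilon_mT+o(T)$.

Apply Proposition 2.4 to $\Theta_n$, conditionally on $\psi_0$, with $\epsilon=1/2$. The measure in the event $\mathcal R$ is a copy of $(\psi_{n+\ell})_*\mu$, scaled by $e^{-S_{n+\ell}}$. Hence
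$$\int_{\chi n}^{C_1n}\mathbb P(\mathcal R^c)\,ds\le C\epsilon_mC_1n+o(n).$$

Let $G(s)=I(b_1\dots b_{n+\ell};Y_s\mid\psi_0)$, where $X=\psi_0(x)$. Then $G(\infty)=(n+\ell)\kappa$. By (4.2) and (4.3), $G(\chi n-a)=\kappa n+o(n)$. Thus
$$\int_{\chi n}^\infty\big(G(s)-G(s-a)\big)\,ds=o(n).$$
The integrand dominates the information in Proposition 2.4. Since $m$ is arbitrary, $\int_{\chi n}^{C_1n}\mathbb E\,\mathsf Q_{\Theta_n}=o(n)$, where the pair mass is conditional on $\psi_0$.

By Lemma 2.2, refining $\mathcal D_{\chi n}(\Theta_n)$ to $\mathcal D_{C_1n}(\Theta_n)$ adds entropy $o(n)$. Finally, $\Theta_n$ is within $Ce^{-S_n}$ of the constant $\psi_0(x)$. So (4.3) gives $H(\mathcal D_{\chi n}(\Theta_n)\mid\psi_0)\le\kappa n+o(n)$. ∎

*Proof of Theorem 1.5.* By (4.3), it remains to show that $\gamma<1$ implies $h\le\kappa$.

For each non-zero difference $f_w-f_{w'}$, choose a value of largest length on $\mathcal K$. Apply Lemma 4.1 to these vectors, normalised. With probability tending to one,
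$$\|\psi_0\circ(f_w-f_{w'})\|\ge e^{-C_2n}\|f_w-f_{w'}\|\quad\text{for all }w,w'\in\mathcal B^n.$$
Lemma 4.2 now gives, for every constant $C$,
$$H(\mathcal D_{Cn}(f_w))\le\kappa n+o(n).$$
By Lemma 3.1, $h_F\le\kappa<\chi$. So Theorem 1.6 applies, and $H(f_w)\le\kappa n+o(n)$. ∎

## 5. Dimension of graphs

We return to the zipper. Passing to a quotient, we may assume that the $T_w\phi$ and the constants span $V$. We identify $V/\mathbb R$ with the linear functionals on $\mathbb R^d$.

Let $G$ be the Zariski closure of the semigroup generated by the $T_i$. It is a group. Let $G^0$ be its identity component, and put $\mathcal S=\{w:T_w\in G^0\}$. Every word can be extended into $\mathcal S$ by adding boundedly many letters. Every $G^0$-invariant subspace properly containing $\mathbb R$ is periodic.

The following construction is in the spirit of Morris and Sert [MS].

**Lemma 5.1.** *Let $1<t<D(\phi)$. There are a finite set $\mathcal B\subset\mathcal S$ and probabilities $p_b$ such that:*

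1. *the intervals $g_b([0,1])$ are disjoint;*
2. *the $T_b$ generate a Zariski dense subgroup of $G^0$, and $(f_b,p_b)$ is admissible;*
3. *$H(p)>\chi+(t-1)\chi_0$, where $\chi_0=-\sum p_b\log\lambda_b$.*

*Proof.* The sums $\sum_{|w|=k}\|A_w\|\lambda_w^{t-1}$ grow exponentially along a subsequence. For block triangular matrices, the growth rate is attained on an irreducible diagonal block [FK]. By Clifford's theorem, that block is a sum of $G^0$-irreducible spaces. Extending words into $\mathcal S$, we find a $G^0$-irreducible subquotient $U$ of $V/\mathbb R$ and $\delta>0$ such that
$$\sum_{w\in\mathcal S,\ |w|=k}\|T_w|_U\|\lambda_w^{t-1}\ge e^{\delta k}$$
for infinitely many $k$. Let $q_w$ be the terms of this sum, normalised to total one. Then
$$H(q)+\sum q_w\log\|T_w|_U\|+(t-1)\sum q_w\log\lambda_w\ge\delta k.\tag{5.1}$$

Let $\mathcal M$ be the linear span of $G^0|_U$. Since $G^0$ is an irreducible variety, we can choose arbitrarily many words of $\mathcal S$ whose operators are in general position in $\mathcal M$. Add the empty word and a fixed finite subset of $\mathcal S$ generating a dense subgroup of $G^0$. Call the resulting set $\mathcal Z$.

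By irreducibility and compactness there is $c_{\mathcal Z}>0$ with the following property. For every unit $\psi\in U$ and unit $\xi\in U^*$, we have $|\xi(T_z\psi)|\ge c_{\mathcal Z}$ for all but $C$ words $z\in\mathcal Z$. Here $C$ does not depend on $\mathcal Z$.

Let $y=0^j1^jy_0$. Here $j$ is a multiple of $|G/G^0|$ exceeding all lengths in $\mathcal Z$, and $y_0\in\mathcal S$ satisfies $g_{y_0}([0,1])\subset(0,1)$. Let $\mathcal B$ consist of the words $wzy$, where $w$ has law $q$ and $z$ is independent and uniform on $\mathcal Z$.

No word $z0^j1^j$ is a prefix of another, which gives (1). The group generated by the $T_b$ contains $T_w^{-1}T_zT_w$ for a fixed $w$ and every $z$, so it is dense in $G^0$. The functions in $V$ vanishing on the attractor of $\{g_b\}$ therefore form a $G^0$-invariant space. They vanish on a dense set, so this space is zero. For large $k$ the maps contract the Euclidean norm, and (2) follows.

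Consider the effect of a connecting word $zy$ and the following $w$ on a vector in $U$. For all but $C$ choices of $z$, its norm is multiplied by at least $c'_{\mathcal Z}\|T_w|_U\|$. For the other choices we lose at most a further factor $e^{-Ck}$. Hence
$$-\chi\ge\sum q_w\log\|T_w|_U\|-Ck/|\mathcal Z|-O_{\mathcal Z}(1).$$
Choose $|\mathcal Z|$ large, and then $k$. Now (5.1) gives (3). ∎

Fix this subsystem. Since $H(p)\le\chi_0$, we have $\chi<H(p)\le\chi_0$.

By Furstenberg and Kifer [FuK], every functional outside some proper subspace almost surely has growth rate $-\chi$. Some $T_u\phi$ lies outside that subspace. Its graph is an affine image of part of the graph of $\phi$, so we may assume that $\phi=\psi_0\circ v$, with $\psi_0$ such a unit functional.

Let $\mathcal N$ be the compact set of stationary measures which are supported on the orbit closure of $\psi_0$ and satisfy $\int\sum_bp_b\log|\psi\circ A_b|\,d\nu=-\chi$.

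Put $\rho=e^{-(\chi-\epsilon)k}$ and $R=2\operatorname{diam}\Gamma+2$. For a unit functional $\psi$ and $w\in\mathcal B^k$, call $(\psi,w)$ *light* if
$$\|A_w\|<\rho\quad\text{and}\quad\mu\{y:|\psi(y)-\psi(f_wx_0)|\le R\rho\}<\rho^{1-\epsilon}.$$
This is an open condition on $\psi$.

**Lemma 5.2.** *Under the hypothesis of Theorem 1.3, for small $\epsilon>0$ and large $k$, light pairs have $\nu\times p^k$-measure at least $1-\epsilon$ for every $\nu\in\mathcal N$.*

*Proof.* No stationary measure has growth rate above $-\chi$, so almost every ergodic component of a member of $\mathcal N$ belongs to $\mathcal N$. Let $\nu\in\mathcal N$ be ergodic.

Among subspaces of least dimension with positive measure, those of largest measure form a finite invariant family. By connectedness each is invariant, and by ergodicity one has full measure. Its proper subspaces are null. Together with the constants it gives a $G^0$-invariant space $W$, spanned by tangents of $\phi$. The action on $W$ defines an admissible quotient system, and $\nu$ satisfies the hypothesis of Theorem 1.5 for it.

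Suppose that two distinct sequences $w,w'\in\mathcal B^n$ gave the same map in this quotient. Neither is a prefix of the other as a word in the original alphabet. So $ww'\ne w'w$, while $T_{ww'}=T_{w'w}$ on $W$. This is an exact overlap, which is excluded.

Hence $h=H(p)>\chi$, and Theorem 1.5 gives $\int\iota(\psi,\infty)\,d\nu=\chi$. By ergodic decomposition this holds for all $\nu\in\mathcal N$. By Dini's theorem, $\int\iota(\psi,s)\,d\nu\to\chi$ uniformly on $\mathcal N$.

For a chain started from $\nu\in\mathcal N$ we have $S_n\ge-\log\|A_w\|$ and $\mathbb ES_n=n\chi$. So $S_n/n\to\chi$ in $L^1$, uniformly in $\nu$. Now (4.2) gives $s^{-1}\int\mathsf H(\psi,s)\,d\nu\to1$ uniformly.

Take $s=\log(1/\rho)$. The intervals of radius $R\rho$ with $\psi_*\mu$-measure at least $\rho^{1-\epsilon}$ meet only $O(\rho^{-(1-\epsilon)})$ cells of $\mathcal D_s$. Their union must have average mass $o(1)$, since the entropy is nearly maximal. Finally, $\mathbb P(\|A_w\|\ge\rho)\to0$. ∎

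*Proof of Theorem 1.3.* We may assume $D(\phi)>1$. Keep the notation above, and take $k\ge1/\epsilon$. Run the chain $\psi_j$ from $\psi_0$, and call a time $j$ light if $(\psi_j,b_{j+1}\dots b_{j+k})$ is light.

By the law of large numbers for martingales, the empirical distributions of these pairs almost surely accumulate only on measures $\nu\times p^k$ with $\nu\in\mathcal N$. So the light times have lower density at least $1-\epsilon$.

For $r>0$ put
$$n=\Big\lfloor\frac{\log(1/r)}{\chi_0+\epsilon}\Big\rfloor,\qquad n'=\Big\lfloor\frac{\log(1/r)}{\chi+\epsilon}\Big\rfloor.$$
By Egorov's theorem, there is a set $\mathcal G$ of sequences, of positive probability, on which the following hold for all sufficiently small $r$:

- $p_{b_1\dots b_n}\le e^{-(H(p)-\epsilon)n}$ and $\lambda_{b_1\dots b_n}\ge e^{-(\chi_0+\epsilon/2)n}$;
- $e^{-S_{n'}}\ge r$;
- at most $2\epsilon n'$ times below $n'$ are not light.

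Map each sequence to the corresponding point of the graph. We bound the probability of the sequences in $\mathcal G$ that land in a ball of radius $r$, centred at height $y$. By Lemma 5.1(1), they all have the same first $n$ letters.

Each of them has at least $M=(n'-n-k-2\epsilon n')/k$ light times in $[n,n'-k]$ belonging to one residue class modulo $k$. There are at most $k2^{n'/k+1}$ possible sets of such times.

Fix one set, and condition on the letters before one of its times $j$. Consider the next blocks of length $k$ that are light and can be continued to one of our sequences. For such a block, $r\le e^{-S_{j+k}}\le\rho e^{-S_j}$. The image of its cylinder has diameter at most $\rho e^{-S_j}\operatorname{diam}\Gamma$ and comes within $r$ of $y$. After rescaling, all these images lie in the interval from the definition of lightness for any one of the blocks. Their total conditional probability is therefore at most $\rho^{1-\epsilon}$.

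Multiplying these bounds, the ball has mass at most
$$e^{-(H(p)-\epsilon)n}\,k2^{n'/k+1}\rho^{(1-\epsilon)M}\le C_k\,r^{\,1+(H(p)-\chi)/\chi_0-O(\epsilon)}.$$
For small $\epsilon$ the exponent exceeds $t$, by Lemma 5.1(3). The mass distribution principle gives $\dim_H\operatorname{Graph}\phi\ge t$. Let $t$ increase to $D(\phi)$. ∎

## 6. An example, compactly supported wavelets

Let $\varphi$ be a continuous, compactly supported solution of
$$\varphi(x)=\sum_{k=0}^Lc_k\varphi(2x-k),\qquad c_0c_L\ne0,$$
with $\int\varphi=1$ and linearly independent integer translates. Continuous, compactly supported, real orthonormal scaling functions have this form, up to translation. Let $(1+z)^r$ be the largest power of $1+z$ dividing $m(z)=\sum c_kz^k$. In the orthonormal case, $r$ is the number of vanishing moments of the wavelet.

Let $V$ be spanned by the restrictions of the translates of $\varphi$ to $[0,1]$. Put $g_i(x)=(x+i)/2$ for $i=0,1$, and
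$$\varrho=\lim_n\Big(\sum_{|w|=n}\|T_w\|_{V/\mathbb R}\Big)^{1/n}.$$

**Proposition 6.1.** *If $r\ge2$, then the graphs of $\varphi$, and of every non-zero finite linear combination of the functions $\varphi(2x-k)$, have Hausdorff and box dimension $1+\log_2\varrho$. In particular, this holds for the wavelet.*

*Proof.* By [JW], $m(z)$ and $m(-z)$ are coprime. Moreover, $\{1\}$ is the only cycle of $z\mapsto z^2$ on whose negatives $m$ vanishes.

Let the $T_i$ act on the coefficient vectors in $\mathbb R^L$ of $\sum a_k\varphi(\cdot+k)$. Their transposes act on polynomials $P$ of degree less than $L$ by
$$m(z)P(z)=(T_0^*P)(z^2)+z\,(T_1^*P)(z^2).$$
Coprimality shows that they are invertible. We determine their invariant subspaces; compare Protasov [Pr].

Let $U\ne0$ be invariant, with greatest common divisor $Q$. Extend the formula to all polynomials. Then $T_1^*(z^jP)$ equals $z^{\lfloor j/2\rfloor}$ times $T_0^*P$ or $T_1^*P$. So a high power of $T_1^*$ sends any given multiple of $Q$ into $U$. By invertibility, $U$ consists of all multiples of $Q$ of degree less than $L$.

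Invariance gives $Q(z^2)\mid m(z)Q(z)$. By coprimality, each root of $Q$ has a square root that is a root of $Q$. So squaring permutes the roots, and $m$ vanishes at their negatives. Hence $Q=(z-1)^j$ with $j\le r$.

Dually, the proper invariant subspaces of $\mathbb R^L$ consist of the polynomial sequences of degree less than $j$. By the Strang–Fix conditions, these correspond bijectively to polynomials of degree less than $j$. Thus $V\cong\mathbb R^L$, and its proper invariant subspaces are spaces of polynomials. Write $\mathcal P$ for the polynomials in $V$. Then $x\in\mathcal P$, and $V/\mathcal P$ is irreducible or zero.

We claim that every periodic subspace $W$ contains $x$. Suppose not. The group $G^0$ preserves $W$, and its action on $\mathcal P$ includes all translations. So $W\cap\mathcal P=\mathbb R$, and $W/\mathbb R$ embeds in $V/\mathcal P$. By Clifford's theorem it is a semisimple $G^0$-module.

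The images of $W$ under $G$ span $V$. Hence $V/\mathbb R$ is semisimple under $G^0$, and so under $G$. This is impossible, because its invariant subspaces form a chain in which the line spanned by $x$ is a proper non-zero member.

The functions $T_wx=g_w$ are distinct, so there are no exact overlaps. Theorem 1.3 gives the stated dimension for every non-polynomial element of $V$. The graphs in question are finite unions of affine copies of graphs of elements of $V$. The leftmost non-zero piece is a copy of $\varphi|_{[0,1]}$, which is a polynomial only if $V=\mathcal P$. In that case $\varrho=1$ and the claim is clear. ∎
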